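\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear,round]{natbib}
\newtheorem{assumption}{Assumption}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{Sparse network asymptotics for markets in equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies sparse bipartite networks whose links compete with, or reinforce, one another. Link payoffs include pair-specific shocks with exponential tails, as in the logit model. Agents have unobserved capacity limits, or rising or falling marginal costs, and these interactions need not be weak. Three outcomes are considered: (i) competitive equilibrium with transfers, which includes the assignment game, (ii) any stable many-to-many matching without transfers, and (iii) the greatest pairwise stable network when links are complements. In each case the equilibrium network can be coupled with a draw from a log-linear model with the same degrees so that the two differ in a \emph{bounded} expected number of links, however large the market. Consequently a Poisson regression with two-way fixed effects is $\sqrt{n}$-consistent and asymptotically normal for the structural surplus coefficients, and its textbook standard errors are correct. The researcher needs no data on prices or capacities, and need not know which of the three models generated the network.

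\smallskip
\noindent\underline{JEL Codes:} C31, C35, C78, D85

\smallskip
\noindent\underline{Keywords:} Sparse Networks, Matching, Assignment Game, Strategic Network Formation, Fixed Effects, Conditional Logit
\end{abstract}
\pagebreak

Suppose that $N$ consumers, indexed by $i$, trade with the suppliers of $M$ products, indexed by $j$. Set $n=N+M$, and write $Y_{ij}=1$ if $i$ buys $j$ and $Y_{ij}=0$ if not. The gain from this trade is
\begin{equation}
U_{ij}=A_i+B_j+Z_{ij}'\beta_0-\ln n+\varepsilon_{ij},\label{eq:surplus}
\end{equation}
where $Z_{ij}$ is observed, $A_i$ and $B_j$ are not, and the $\varepsilon_{ij}$ are independent logistic shocks. The term $-\ln n$ keeps the expected number of trades per agent bounded. If trade occurs whenever $U_{ij}>0$, then links are independent given agents' attributes. \citet{Graham20,Graham24} develops the limit theory of logistic regression for sparse networks with this conditional independence property. He points out that his framework does not speak to substitution or complementarity, that it excludes one-to-one matching, and that the regression function need not be structural.

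These qualifications matter in many applications. Think of a dealer in rare books. She holds a single copy of each title, and her customers have limited shelf space. Similarly a bank has limited funds, and a venture capitalist sits on a limited number of boards. Two problems then arise.

First, a trade with $U_{ij}>0$ may fail to occur because one of the parties has something better to do. The probability of a link now depends on the whole market, and has no closed form. It is not evident that any regression recovers $\beta_0$.

Second, dependence is no longer confined to dyads which share an agent. A collector who outbids a rival sends that rival to another title, whose buyer moves on to a third, and so on. The usual justification for dyadic standard errors is lost.

I show that, in a sparse network, fixed effects solve both problems. Theorem \ref{thm:coupling} says that, after changing $O(1)$ of its links, the equilibrium network has the same distribution, given its degrees, as an array of independent Poisson counts with means proportional to $\exp(Z_{ij}'\beta_0)$. Equilibrium decides how many partners each agent has. It has almost no further effect on who those partners are. Theorem \ref{thm:clt} deduces that Poisson regression with consumer and product effects estimates $\beta_0$ at rate $\sqrt n$, with no asymptotic bias and with variance given by the inverse Hessian. Both theorems hold with transfers, without transfers, and when links are complements. Capacities and costs are unknown and may differ across agents.

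The paper relates to two literatures. The first concerns matching with transfers. Following \citet{CS06}, this literature assumes that unobserved surplus is \emph{separable}: an agent's shock depends only on her partner's observed type \citep{DG14,GS22}. Separability rules out the pair-specific shocks in \eqref{eq:surplus}. \citet{CNS26} survey the approach and examine, partly by simulation, how it fares when separability fails. \citet{Fox18} estimates many-to-many games using a rank order property of match probabilities. Assignment problems with pair-specific shocks are well studied in probability \citep[e.g.,][]{Aldous01}, but I know of no earlier distribution theory for estimators of their surplus function, even in the one-to-one case.

The second literature concerns large networks with interdependent links. \citet{Dagsvik00} and \citet{Menzel15} derive logit-type limits for matching without transfers, and \citet{Menzel16} extends these to network formation. The insight that exponential tails make limiting link probabilities factor is due to this work. \citet{LM19} prove a central limit theorem when interactions are subcritical and equilibrium selection is decentralized. \citet{Menzel21} allows strong interactions in pairwise stable networks; his Gaussian approximation has a bias and a variance which depend on the model of interaction. These papers allow externalities which I do not. Here interdependence operates only through the \emph{number} of links an agent has, so that a taste for transitivity, for example, is excluded. In return the interaction need not be specified, competitive equilibrium is covered, and the approximation is a finite sample one for the entire network.

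Throughout, an \emph{agent} $v$ is a consumer or a product, and a network $y$ is identified with its set of links. The degree of $v$ in $y$ is $d_v(y)$. The observed network is $\bY=[Y_{ij}]$ and its vector of degrees is $\bD$. The letters $c$ and $C$ denote positive constants which may change from line to line. They depend only on the constant $\kappa$ introduced below.

\section{Population and equilibrium assumptions}

All attributes of agents, observed or not, are conditioned on. They determine a matrix $[\Phi_{ij}]$ of systematic surpluses; in \eqref{eq:surplus}, $\Phi_{ij}=A_i+B_j+Z_{ij}'\beta_0$. This form is not needed for Theorem \ref{thm:coupling}, where $\Phi$ may, for instance, be sampled from any bounded graphon. Write $K_{ij}=\exp(\Phi_{ij})$.

\subsection*{Equilibrium}

\textbf{Model 1 (Transfers and rising marginal costs).} Link $ij$ generates surplus $U_{ij}$. The $d$th link of agent $v$ costs $\gamma_v(d)$, where $0\le\gamma_v(1)\le\gamma_v(2)\le\cdots\le\infty$. With $\Gamma_v(d)=\gamma_v(1)+\cdots+\gamma_v(d)$, the network $\bY$ maximizes
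\begin{equation}
\sum_{ij\in y}U_{ij}-\sum_v\Gamma_v\left(d_v(y)\right).\label{eq:welfare}
\end{equation}
This is the competitive equilibrium allocation when each link has its own price \citep{HKNOW13}. An infinite marginal cost is a capacity limit. If $\gamma_v(2)=\infty$ for all $v$, we have the assignment game of \citet{SS71}.

\medskip
\noindent\textbf{Model 2 (No transfers).} Link $ij$ is worth $U^c_{ij}$ to $i$ and $U^p_{ij}$ to $j$. Agent $v$ has a quota $q_v\ge1$. A network is feasible if it respects the quotas and both values are positive on each of its links. Let $t_v(y)$ be the value to $v$ of its worst link if $d_v(y)=q_v$, and zero otherwise. A dyad $ij\notin y$ \emph{blocks} $y$ if $U^c_{ij}>t_i(y)$ and $U^p_{ij}>t_j(y)$. A feasible network with no blocking dyad is \emph{stable}. The network $\bY$ is any stable network. The rule selecting it may depend on all the shocks in any measurable way.

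\medskip
\noindent\textbf{Model 3 (Complements).} Surplus is as in Model 1, but $\gamma_v(1)\ge\gamma_v(2)\ge\cdots\ge0$. This describes economies of scale, or a taste for popular partners. Call $y$ \emph{self-supporting} if
\[
U_{ij}\ge\gamma_i(d_i(y))+\gamma_j(d_j(y))\quad\text{for all }ij\in y.
\]
A union of self-supporting networks is self-supporting, and $\bY$ is the largest one. It is the greatest network which is pairwise stable with transfers \citep[cf.][]{Miyauchi16}.

\subsection*{Sequence of markets}

Everything above may vary with $n$, subject to two conditions involving a fixed constant $\kappa$.

\begin{assumption}\label{ass:sparse}
\textsc{(Sparsity)} $\min(N,M)\ge n/\kappa$ and $|\Phi_{ij}|\le\kappa$ for all $i,j$. In Models 1 and 3, $\gamma_v(1)\le\kappa$ for all $v$.
\end{assumption}

\begin{assumption}\label{ass:shocks}
\textsc{(Shocks)} Link values are continuously distributed and independent across dyads. In Models 1 and 3 the density of $U_{ij}$ at $u>0$, and in Model 2 that of $(U^c_{ij},U^p_{ij})$ at $u,u'>0$, are respectively
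\[
\frac{K_{ij}}{n}e^{-u}\left(1+\rho_{ij}(u)\right)\quad\text{and}\quad\frac{K_{ij}}{n}e^{-u-u'}\left(1+\rho_{ij}(u,u')\right),\qquad|\rho_{ij}|\le\kappa/n .
\]
\end{assumption}

In Models 1 and 3, Assumption \ref{ass:shocks} holds when $U_{ij}=\Phi_{ij}-\ln n+\varepsilon_{ij}$ with logistic or Gumbel $\varepsilon_{ij}$. In Model 2 it holds when $U^c_{ij}$ has this form and products rank consumers by independent lotteries (take $U^p_{ij}$ standard exponential). It also holds when $U^s_{ij}=\Phi^s_{ij}-\frac12\ln n+\varepsilon^s_{ij}$ for $s=c,p$, with bounded $\Phi^s$, independent standard exponential shocks, and $\Phi=\Phi^c+\Phi^p$.\footnote{With Gumbel shocks on both sides under this last scaling, $\rho_{ij}$ is of order $n^{-1/2}$. That case is not covered.}

Call a dyad a \emph{candidate} if its surplus is positive or, in Model 2, if both its values are. Only candidates affect the equilibrium. Because $\kappa$ is arbitrary, so is the mean number of candidates per agent. The links whose status depends on other links may therefore form a giant component.

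\section{Composite likelihood estimator}

Discard agents who have no links, and treat the remaining $Y_{ij}$ as though they were independent Poisson counts. The profile composite log-likelihood is
\[
L_n(\beta)=\max_{\alpha^c,\alpha^p}\sum_{i,j}\left\{Y_{ij}\left(\alpha^c_i+\alpha^p_j+Z_{ij}'\beta\right)-\exp\left(\alpha^c_i+\alpha^p_j+Z_{ij}'\beta\right)\right\},
\]
and $\hat\beta$ is its maximizer. The fitted values $\lambda_{ij}(\beta)$ form the unique array with margins $\bD$ obtained by rescaling the rows and columns of $[\exp(Z_{ij}'\beta)]$ \citep{Sinkhorn67}. The function $L_n$ is concave, with gradient and negative Hessian
\[
S_n(\beta)=\sum_{i,j}\left(Y_{ij}-\lambda_{ij}(\beta)\right)Z_{ij},\qquad H_n(\beta)=\sum_{i,j}\lambda_{ij}(\beta)\tilde Z_{ij}(\beta)\tilde Z_{ij}(\beta)'.
\]
Here $\tilde Z_{ij}(\beta)$ is the residual from the $\lambda(\beta)$-weighted regression of $Z_{ij}$ on consumer and product dummies.

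\begin{assumption}\label{ass:index}
\textsc{(Surplus Function)} $\Phi_{ij}=A_i+B_j+Z_{ij}'\beta_0$, where $Z_{ij}$ has fixed dimension and $\|Z_{ij}\|\le\kappa$.
\end{assumption}

\begin{assumption}\label{ass:id}
\textsc{(Identification)} Let $\dot Z_{ikjl}=Z_{ij}+Z_{kl}-Z_{il}-Z_{kj}$ for consumers $i,k$ and products $j,l$. The smallest eigenvalue of $(NM)^{-2}\sum_{i,k,j,l}\dot Z_{ikjl}\dot Z_{ikjl}'$ is at least $1/\kappa$.
\end{assumption}

Assumption \ref{ass:id} asks that the regressors not be absorbed by the fixed effects. No restriction is placed on how $A_i$, $B_j$, costs and quotas are related to the regressors.

\section{Sparse network asymptotics}

For a degree vector $\bd$, define a law on arrays of non-negative integers with margins $\bd$ by
\begin{equation}
\Pi_{\bd}(y)\propto\prod_{i,j}\frac{K_{ij}^{y_{ij}}}{y_{ij}!}.\label{eq:Pi}
\end{equation}
On binary arrays this is proportional to the conditional logit likelihood. It does not involve costs or quotas and, under Assumption \ref{ass:index}, it does not involve $A_i$ or $B_j$ either. I compare the law of $\bY$ with \eqref{eq:Pi} in two steps, sketched here and carried out in Appendix \ref{app:thm1}.

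A \emph{switch} replaces two links $ij$ and $kl$ by $il$ and $kj$. It leaves all degrees, and so all costs, as they were. Between binary arrays it multiplies \eqref{eq:Pi} by $K_{il}K_{kj}/(K_{ij}K_{kl})$. The extent to which $\bY$ violates this rule is
\begin{equation}
\delta_n=\sum_{i\ne k}\sum_{j\ne l}\sum_g\left|\frac{\Pr(\bY=g+ij+kl)}{K_{ij}K_{kl}}-\frac{\Pr(\bY=g+il+kj)}{K_{il}K_{kj}}\right|,\label{eq:delta}
\end{equation}
where $g$ ranges over networks containing none of the four dyads. Trivially $\delta_n=O(n^2)$.

The first step shows that $\delta_n=O(n)$; in Model 2 this is done for the consumer-optimal network. To see why, consider Model 1. A link forms when its surplus exceeds the opportunity cost of the capacity which it uses. If that cost were the sum of a consumer term and a product term, then exponential tails would turn it into a product of two factors, which a switch preserves. Additivity fails to the extent that using capacity at $i$ moves the shadow price of $j$. Now a sparse market contains many consumers with just one candidate. If shadow prices moved appreciably, many of them would enter or leave the market. But one unit of capacity changes the degree of at most one other agent. So the effect of $i$, summed over \emph{all} products, is bounded.

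The second step is a transportation inequality, Lemma \ref{lem:transport} in Appendix \ref{app:lemmas}. It implies that $\bY$ can be turned into a draw from \eqref{eq:Pi} by changing $O(1+\delta_n/n)$ links on average.

\begin{thm}\label{thm:coupling}
Let Assumptions \ref{ass:sparse} and \ref{ass:shocks} hold. In each of Models 1, 2 and 3 there is, on an enlarged probability space, an array $\bY^*$ whose conditional law given $\bD$ is $\Pi_{\bD}$, and
\[
\E\sum_{i,j}\left|Y_{ij}-Y^*_{ij}\right|\le C .
\]
The constant $C$ depends only on $\kappa$.
\end{thm}

The network has order $n$ links, and sums over them fluctuate at order $\sqrt n$, so an error of $O(1)$ links is negligible. In particular $\bY$ and $\bY^*$ have the same fitted values, and their scores differ by $O_p(1)$. Lemma \ref{lem:mgf} shows that the score of $\bY^*$ is approximately normal with mean zero and variance $H_n(\beta_0)$. This leads to the second result, proved in Appendix \ref{app:thm2}.

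\begin{thm}\label{thm:clt}
Let Assumptions \ref{ass:sparse} to \ref{ass:id} hold. In each of Models 1, 2 and 3, with probability approaching one, $\hat\beta$ exists and is unique, and the eigenvalues of $H_n(\hat\beta)/n$ lie in $[c,C]$. Moreover, as $n\to\infty$,
\[
H_n(\hat\beta)^{1/2}\left(\hat\beta-\beta_0\right)\overset{D}{\rightarrow}\mathcal N(0,I).
\]
\end{thm}

The Poisson model is wrong about both the marginal distribution of the links and their dependence. It also has order $n$ incidental parameters. Nevertheless its default confidence intervals for $\beta_0$ are asymptotically exact. Since the sequence of markets is arbitrary, this is true uniformly over all primitives satisfying the assumptions. The degree distribution need not converge. In Model 3, for example, the market may sit at a tipping point between few links and many.

\section{Extensions and discussion}

This section relates the theorems to pooled logistic regression and to existing methods for matching data, and then lists some questions they leave open.

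\subsection*{Pooled logistic regression}

Suppose, as in \citet{Graham20}, that $Z_{ij}=z(W_i,X_j)$, where $W_i$ and $X_j$ take finitely many values, and let each value have a non-vanishing share. Run a Poisson regression with one dummy for each \emph{value} of $W$ and of $X$. Let $\mu_{wx}$ be its fitted cell totals at $\beta$, with margins $\mu_{w+}$ and $\mu_{+x}$. The array $D_iD_j\mu_{W_iX_j}/(\mu_{W_i+}\mu_{+X_j})$ has margins $\bD$ and the required product form, so it equals $\lambda(\beta)$. This small regression therefore reproduces $\hat\beta$ and $H_n$.

Its fitted probabilities are $O_p(1/n)$. Replacing the Poisson by the logit thus changes the score by $O_p(1)$, against a Hessian of order $n$. So a pooled logit with saturated main effects also estimates $\beta_0$, and its conventional standard errors are valid for those coefficients. This includes one-to-one matching markets.

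\subsection*{Matching without separability}

For any $\Phi$, let $\lambda$ maximize $\sum_{i,j}\lambda_{ij}(\Phi_{ij}-\ln\lambda_{ij})$ among arrays with margins $\bD$. Theorem \ref{thm:coupling} and Lemma \ref{lem:mgf}(ii) give
\[
\sum_{i,j}\left|\Pr(Y_{ij}=1)-\E\lambda_{ij}\right|\le C,
\]
although both arrays have total mass of order $n$. Up to the scale of $\Phi$, this is the entropic optimal transport problem which separable logit models lead to \citep{DG14}, and \citet{GS24} use a two-way Poisson regression to estimate such models. The implied pattern of sorting among matched agents is therefore also correct when shocks are entirely pair-specific. Formulas which use the number of unmatched agents are not covered, since the theorems are silent about the law of $\bD$.

The bound $\delta_n=O(n)$ has its own interpretation. Averaged over tetrads, the odds of the pairing $\{ij,kl\}$ against $\{il,kj\}$ are $\exp(\dot Z_{ikjl}'\beta_0)$, up to a relative error of order $1/n$. This is the identity behind the tetrad estimators of \citet{Graham17} and \citet{Jochmans18}, who derive it for conditionally independent links. It also gives an approximate rank order property.

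\subsection*{Questions for further research}

The proofs rely on slack: a positive fraction of agents have few candidates. They do not cover markets in which everyone is matched, or unbounded fixed effects, and the constant $C$ which they deliver grows quickly with $\kappa$. I do not know whether Theorem \ref{thm:coupling} holds when some agents have rising and others falling marginal costs. Nor do I claim that $\hat\beta$ is efficient. Finally, counterfactuals which change degrees depend on costs, and it remains to work out what $\bD$ reveals about those.

\appendix
\begin{center}
\textbf{\Large Appendix}
\end{center}

Appendix \ref{app:lemmas} collects four lemmata, and Appendices \ref{app:thm1} and \ref{app:thm2} prove the theorems. I take $n$ larger than a constant depending on $\kappa$, since Theorem \ref{thm:coupling} is trivial otherwise. Each dyad is then a candidate with probability between $c/n$ and $C/n$. Ties have probability zero and are ignored.

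\section{Preliminary lemmata and proofs}\label{app:lemmas}

Given a degree vector $\bd$ with $m$ links, give each agent $v$ a set of $d_v$ \emph{stubs}. Let $a,a'$ denote consumer stubs and $b,b'$ product stubs. A \emph{system} of size $m$ consists of $m$ stubs on each side and weights $K_{ab}$ with $|\ln K_{ab}|\le2\kappa$. It defines a law on perfect matchings of the stubs,
\[
\pi(\sigma)\propto\prod_{ab\in\sigma}K_{ab}.
\]
Exactly $\prod_vd_v!/\prod_{i,j}y_{ij}!$ matchings produce the array $y$. Hence, if stubs inherit their owners' weights, $\pi$ induces $\Pi_{\bd}$.

Write $p(ab)=\pi(ab\in\sigma)$. Conditioning on $ab\in\sigma$ leaves the system obtained by deleting $a$ and $b$. For measures of equal mass on matchings, let $\cW$ be the transportation distance with cost $|\sigma\setminus\sigma'|$. Set $\eta=e^{-8\kappa}$. The second part of the first lemma is a form of what \citet{CZ23} call coupling independence.

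\begin{lem}\label{lem:basic}
\textsc{(Conditioning on One Pair)} In any system, $\eta/m\le p(ab)\le1/(\eta m)$ and
\[
\cW\left(\pi(\cdot\mid ab),\pi(\cdot\mid ab')\right)\le1+1/\eta .
\]
\end{lem}

\begin{proof}
Interchanging $b$ and $b'$ maps matchings containing $ab$ bijectively to those containing $ab'$, and alters two weights. So $p(ab)/p(ab')\in[\eta,1/\eta]$, which gives the first claim.

After conditioning, the two remaining systems agree except for one stub. Draw the partner of the odd stub in each. By the first claim the two draws can be made equal with probability at least $\eta$. In that case the systems left over coincide, and we match them identically. Otherwise they again agree except for one stub, and we repeat. Each round adds at most one to the cost, and the expected number of rounds is at most $1/\eta$.
\end{proof}

For a function $r\ge0$ on matchings, let $\bar r=\E_\pi r$ and
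\[
\cE(r)=\E\left|r(\sigma)-r(\sigma^\dagger)\right|,
\]
where $\sigma\sim\pi$ and $\sigma^\dagger$ results from switching two pairs of $\sigma$ chosen uniformly at random. Set $\cE=0$ if $m\le1$. The next lemma is in the spirit of the comparison bounds of \citet{BN19} and \citet{RR19}, but does not require the weights to be close to constant.

\begin{lem}\label{lem:transport}
\textsc{(Transportation Inequality)} In any system, $\cW(r\pi,\bar r\pi)\le Cm\,\cE(r)$.
\end{lem}

\begin{proof}
Let $\bar r(ab)$ and $\bar r(ab,a'b')$ be the conditional means of $r$ given the indicated pairs. Let $\cE_{ab}$ be the value of $\cE$ in the system conditioned on $ab$. Counting the switches which avoid $a$ shows that, for $m\ge3$,
\begin{equation}
\sum_bp(ab)\cE_{ab}\le\frac{m}{m-2}\cE(r)\quad\text{for each }a,\qquad\frac1m\sum_{a,b}p(ab)\cE_{ab}=\cE(r).\label{eq:energy}
\end{equation}
For $m=2$ every $\cE_{ab}$ is zero.

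\emph{Step 1: one-pair marginals.} Call $\omega(a,b)$ \emph{admissible} if it equals $\omega_1(a)\omega_2(b\mid a)$ or $\omega_1(b)\omega_2(a\mid b)$, where each factor is a sub-probability vector with entries at most $2/(\eta m)$. Let $G_m$ be the least constant such that
\begin{equation}
\sum_{a,b}\omega(a,b)\left|\bar r(ab)-\bar r\right|\le G_m\,\cE(r)\label{eq:marginal}
\end{equation}
for all systems of size $m$, all $r$ and all admissible $\omega$. Clearly $G_1=0$. I show that $\sup_mG_m\le C$. By symmetry take $\omega=\omega_1(a)\omega_2(b\mid a)$.

Fix $a$ and $b\ne b'$. For $a'\ne a$ put $x(a')=\pi(a'b'\mid ab)$ and $x'(a')=\pi(a'b\mid ab')$. By Lemma \ref{lem:basic}, $x=\theta x'+(1-\theta)q$, where $\theta=\eta^2/2$ and $q$ is a probability vector with entries at most $2/(\eta(m-1))$. Now
\[
\bar r(ab)=\sum_{a'}x(a')\bar r(ab,a'b'),\qquad\bar r(ab')=\sum_{a'}x'(a')\bar r(ab',a'b),
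\]
and therefore
\begin{align}
\left|\bar r(ab)-\bar r(ab')\right|\le{}&\sum_{a'}x(a')\left|\bar r(ab,a'b')-\bar r(ab',a'b)\right|\nonumber\\
&+(1-\theta)\sum_{a'}q(a')\left|\bar r(ab',a'b)-\bar r(ab')\right|.\label{eq:recursion}
\end{align}
Multiply by $\omega(a,b)p(ab')$ and sum over $a$ and $b\ne b'$. Since $\bar r=\sum_{b'}p(ab')\bar r(ab')$, the result bounds the left side of \eqref{eq:marginal}.

Consider the first term. The rest of the matching has the same law given $\{ab,a'b'\}$ as given $\{ab',a'b\}$. So the absolute difference is at most the mean absolute change in $r$ caused by this switch, given $\{ab,a'b'\}$. Its weight is $\omega(a,b)p(ab')x(a')\le Cm^{-2}\pi(ab,a'b'\in\sigma)$. The first term thus contributes at most $C\cE(r)$.

In the second term fix $a$ and $b'$. The weights $(a',b)\mapsto\omega_2(b\mid a)q(a')$, in which $q$ depends on $b$, are admissible for the system conditioned on $ab'$. The second term thus contributes at most
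\[
(1-\theta)G_{m-1}\sum_a\omega_1(a)\sum_{b'}p(ab')\cE_{ab'}.
\]
By \eqref{eq:energy}, $G_2\le C$ and $G_m\le C+(1-\theta)\frac{m}{m-2}G_{m-1}$ for $m\ge3$. The coefficient is at most $1-\theta/2$ once $m\ge4/\theta$. Hence $G=\sup_mG_m\le C$.

\emph{Step 2: induction on $m$.} I prove the lemma with constant $C'=(1+1/\eta)G$. It is trivial for $m=1$. Decompose both measures according to the partner of $a$. The triangle inequality and Lemma \ref{lem:basic} give
\begin{align*}
\cW(r\pi,\bar r\pi)\le{}&\sum_bp(ab)\,\cW\big(r\pi(\cdot\mid ab),\bar r(ab)\pi(\cdot\mid ab)\big)\\
&+(1+1/\eta)\sum_bp(ab)\left|\bar r(ab)-\bar r\right|.
\end{align*}
Average over $a$. The first term is then at most $C'(m-1)\cE(r)$, by induction and \eqref{eq:energy}. The second is at most $C'\cE(r)$, because $p(ab)/m$ is admissible.
\end{proof}

Approximations related to the next lemma appear in \citet{McCullagh14} and \citet{HLP24}. I give a direct proof for arbitrary bounded weights.

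\begin{lem}\label{lem:mgf}
\textsc{(Normality under $\Pi_{\bd}$)} Fix $\bd$ with $m\ge1$ links, and let $|\Phi_{ij}|\le\kappa$ and $\|Z_{ij}\|\le\kappa$. Let $\lambda(t)$ be the rescaling of $[\exp(\Phi_{ij}+Z_{ij}'t)]$ with margins $\bd$, and let $H(t)=\sum\lambda_{ij}(t)\tilde Z_{ij}\tilde Z_{ij}'$, with $\lambda(t)$-weighted residuals. If $y\sim\Pi_{\bd}$ and $\|t\|\le1$, then
\begin{enumerate}
\item[(i)] $\lambda_{ij}(t)\ge c\,d_id_j/m$ and $e^{-C\|t\|}H(0)\preceq H(t)\preceq e^{C\|t\|}H(0)$;
\item[(ii)] $\sum_{i,j}|\E y_{ij}-\lambda_{ij}(0)|\le C$;
\item[(iii)] $\left|\ln\E\exp\left\{\sum_{i,j}(y_{ij}-\lambda_{ij}(0))Z_{ij}'t\right\}-\frac12t'H(0)t\right|\le C\left(\|t\|+m\|t\|^3\right)$.
\end{enumerate}
\end{lem}

\begin{proof}
Work with stubs and weights $K_{ab}=\exp(\Phi_{ab}+Z_{ab}'t)$. Then $\lambda_{ab}=\lambda_{ij}/(d_id_j)$ is the doubly stochastic rescaling of $K$. The margin equations show that any two row factors, and any two column factors, have bounded ratio. So $c/m\le\lambda_{ab}\le C/m$.

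I use the following fact. Suppose $c/m\le w_{ab}\le C/m$ and $|z_{ab}|\le1$, and let $f_a+h_b$ be the $w$-weighted least squares fit to $z$. Then
\begin{equation}
|f_a+h_b|\le C.\label{eq:fit}
\end{equation}
Indeed $f_a$ is an average of $z_{ab}-h_b$ with weights at least $c/m$. So the ranges satisfy $\operatorname{osc}f\le2+(1-c)\operatorname{osc}h$, and likewise with $f$ and $h$ interchanged. Both ranges are therefore bounded, and the fit has the same weighted mean as $z$.

(i) The scaling is smooth in $t$ by the implicit function theorem. The derivative of $\ln\lambda_{ab}(st)$ in $s$ is $Z_{ab}'t$ plus an additive array. As the margins are constant, it is $\lambda$-orthogonal to all additive arrays, so it equals $\tilde Z_{ab}'t$. By \eqref{eq:fit}, $|\ln\lambda_{ab}(t)-\ln\lambda_{ab}(0)|\le C\|t\|$. The comparison follows since $u'H(t)u=\min_{f,h}\sum\lambda_{ab}(t)(Z_{ab}'u-f_a-h_b)^2$.

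(ii) I show that $\sum_{a,b}|p(ab)-\lambda_{ab}|\le C$ in every system. Lemma \ref{lem:basic} implies $\cW(\pi(\cdot\mid ab),\pi)\le C$, so
\[
\sum_{a,b,a',b'}\left|\pi(ab,a'b'\in\sigma)-p(ab)p(a'b')\right|\le Cm .
\]
For $a\ne a'$ and $b\ne b'$, the ratio $\pi(ab,a'b'\in\sigma)/(K_{ab}K_{a'b'})$ is symmetric in $b$ and $b'$. With $x_{ab}=p(ab)/K_{ab}$ it follows that
\[
\sum_{a,b,a',b'}|x_{ab}x_{a'b'}-x_{ab'}x_{a'b}|\le Cm .
\]
Move the sum over $a',b'$ inside the absolute value and divide by $x_{++}\ge cm$, where $+$ denotes summation. This gives $\sum|p-p^\circ|\le C$ for $p^\circ_{ab}=K_{ab}x_{a+}x_{+b}/x_{++}$.

Both $p^\circ$ and $\lambda$ are rescalings of $K$ with entries in $[c/m,C/m]$. By the mean value theorem $p^\circ-\lambda=w\cdot(\ln p^\circ-\ln\lambda)$, where $w_{ab}\in[c/m,C/m]$ and the difference of logarithms is additive. Take any $z$ with $|z_{ab}|\le1$, and its $w$-weighted fit. Then
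\[
\sum(p^\circ-\lambda)z=\sum(p^\circ-\lambda)(f_a+h_b)=\sum(p^\circ-p)(f_a+h_b)\le C .
\]
The first equality is orthogonality of the residual. The second holds because $p$ and $\lambda$ have the same margins. Hence $\sum|p^\circ-\lambda|\le C$, as required.

(iii) The derivative of $\ln\E\exp\{s\sum y_{ij}Z_{ij}'t\}$ in $s\in[0,1]$ is the mean of $\sum y_{ij}Z_{ij}'t$ in the system tilted by $st$. By the proof of (ii) this is within $C\|t\|$ of $\sum\lambda_{ij}(st)Z_{ij}'t$, whose own derivative is $t'H(st)t$. Integrate twice, using (i) and $H(0)\preceq CmI$.
\end{proof}

Call a candidate \emph{solitary} if neither of its agents has another candidate and, in Models 1 and 3, its surplus exceeds $2\kappa$. In all three models every solitary candidate belongs to $\bY$. Let $J_v$ indicate that $v$ belongs to a solitary candidate.

\begin{lem}\label{lem:solitary}
\textsc{(Solitary Links)} Under Assumptions \ref{ass:sparse} and \ref{ass:shocks}, $\Pr(cn\le|\bY|\le Cn)\ge1-C/n$. If Assumptions \ref{ass:index} and \ref{ass:id} also hold then, with probability approaching one,
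\[
Q_n=\sum_{i,k,j,l}J_iJ_kJ_jJ_l\,\dot Z_{ikjl}\dot Z_{ikjl}'\succeq cn^4I .
\]
\end{lem}

\begin{proof}
For $i\ne k$ and $j\ne l$ there are at least $cn^4$ ways to assign these agents four distinct partners outside the tetrad. Each assignment yields four solitary candidates with probability at least $(c/n)^4(1-C/n)^{8n}$, and these events are disjoint. So $\E J_iJ_kJ_jJ_l\ge c$, whence $\E\sum_iJ_i\ge cn$ and $\E Q_n\succeq cn^4I$.

Resampling one dyad changes at most four of the $J_v$, and changes any with probability at most $C/n$. By the Efron--Stein inequality, $\sum_iJ_i$ has variance at most $Cn$, and each entry of $Q_n$ has variance at most $Cn^7$. The number of candidates has mean and variance at most $Cn$. Chebyshev's inequality gives both claims.
\end{proof}

\section{Proof of Theorem \ref{thm:coupling}}\label{app:thm1}

In Model 2, take $\bY$ to be the consumer-optimal stable network until the final subsection.

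\subsection*{From switches to a coupling}

Fix $\bd$, with $m$ links. For each network $y$ with these degrees, spread $\Pr(\bY=y)$ evenly over the $\prod_vd_v!$ stub matchings which produce $y$. Write the resulting measure as $r_{\bd}\pi$. Its mass is $\Pr(\bD=\bd)$, and $r_{\bd}(\sigma)$ depends only on the array which $\sigma$ produces.

If $m\ge cn$, use the coupling of Lemma \ref{lem:transport}. For the other $\bd$ use any coupling; by Lemma \ref{lem:solitary} these contribute at most $2cn\cdot C/n$ in total. Passing from matchings to arrays, we obtain $\bY^*$ with the required law and
\[
\E\sum_{i,j}|Y_{ij}-Y^*_{ij}|\le C+\frac Cn\sum_{\bd}\sum_\sigma\sum_{\sigma^\dagger}\pi(\sigma)\left|r_{\bd}(\sigma)-r_{\bd}(\sigma^\dagger)\right|,
\]
where $\sigma^\dagger$ ranges over the switches of $\sigma$.

A term vanishes if the two switched pairs share an agent, or if neither array is binary. Terms in which both arrays are binary sum to at most $C\delta_n$. If exactly one array is binary, then in that array the two switched links are joined by a third. Since $\pi(\sigma)\le C\pi(\sigma^\dagger)$, such terms sum to at most $C$ times the expected number of three-link paths in $\bY$. That expectation is at most $n^4(C/n)^3$. Therefore
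\begin{equation}
\E\sum_{i,j}|Y_{ij}-Y^*_{ij}|\le C(1+\delta_n/n).\label{eq:reduction}
\end{equation}

Now fix a tetrad and let $F=\{ij,kl,il,kj\}$. Let $\nu$ be the law under which dyads outside $F$ have their true distribution, the values on $ij$ and $kl$ are independent standard exponentials, and $il$ and $kj$ are not candidates. Define $\nu'$ with the two pairings interchanged.

On the event that $ij$ and $kl$ are the only candidates in $F$, the true law of the candidates and their values is $n^{-2}K_{ij}K_{kl}(1+O(1/n))\nu$, by Assumption \ref{ass:shocks}. The probability of three or more candidates in $F$ is at most $Cn^{-3}$. Hence
\[
\delta_n\le Cn+\frac{1}{n^2}\sum_{i\ne k}\sum_{j\ne l}\Delta_{ikjl},\qquad\Delta_{ikjl}=\sum_g\left|\nu(\bY=g+ij+kl)-\nu'(\bY=g+il+kj)\right|.
\]
In view of \eqref{eq:reduction}, it is enough to show that
\begin{equation}
\sum_{i\ne k}\sum_{j\ne l}\Delta_{ikjl}\le Cn^3.\label{eq:goal}
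\end{equation}

\subsection*{Model 1}

For a set $T$ of agents, let $y(T)$ maximize
\[
\sum_{ij\in y}U_{ij}-\sum_v\Gamma_v\left(d_v(y)+\mathbf 1(v\in T)\right),
\]
and let $\mathcal V(T)$ be the maximum. It is finite, and the maximizer is almost surely unique. The opportunity cost $\tau_T=\mathcal V(\emptyset)-\mathcal V(T)$ is non-negative and increasing in $T$. These are the cavity variables familiar from the random assignment problem \citep{Aldous01}. Define
\[
\zeta_{ij}=\left|e^{-\tau_j}-e^{-(\tau_{ij}-\tau_i)}\right|\le1 .
\]
Both $\tau_j$ and $\tau_{ij}-\tau_i$ lie in $[0,\tau_{ij}]$, so
\begin{equation}
e^{-\tau_{ij}}\left|\tau_{ij}-\tau_i-\tau_j\right|\le\zeta_{ij}.\label{eq:zeta}
\end{equation}

\emph{Step 1: at most one agent other than $i$ has different degrees in $y=y(\emptyset)$ and $y'=y(\{i\})$.} Direct the links of $y'\setminus y$ from consumer to product, and those of $y\setminus y'$ the other way. This directed graph splits into edge-disjoint cycles and paths, with $|d_v(y)-d_v(y')|$ paths having an endpoint at $v$, all oriented alike at $v$.

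Exchange one such piece between $y$ and $y'$. The total link surplus of the two networks is unchanged. Degrees change only at the endpoints of a path, where $d_v(y)$ and $d_v(y')$ each move one unit towards the other. By convexity of $\Gamma_v$ this does not raise the sum of the two costs at an endpoint $v\ne i$. At $i$ the costs are evaluated at $d_i(y)$ and $d_i(y')+1$, and the same is true unless $d_i(y')=d_i(y)-1$.

Uniqueness of the maximizers requires every exchange to lower the sum of the two objectives. So every piece is a path with an endpoint at $i$, and there is at most one.

\emph{Step 2: $\sum_j\E\zeta_{ij}\le C$ for each $i$.} I use consumers with a single candidate as probes, much as \citet{Wastlund09} uses an added vertex. For $k\ne i$, a superscript $-k$ refers to the market without consumer $k$. Let $\mathcal T_{kj}$ be the event that $k$ has no candidate other than $kj$, and that $U_{kj}-\gamma_k(1)$ lies between $\tau^{-k}_j$ and $\tau^{-k}_{ij}-\tau^{-k}_i$. By Assumptions \ref{ass:sparse} and \ref{ass:shocks},
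\[
\Pr(\mathcal T_{kj})\ge\frac cn\E\zeta^{-k}_{ij}\ge\frac cn\E\left[\zeta_{ij}\mathbf 1(k\text{ has no candidate})\right].
\]
On $\mathcal T_{kj}$, consumer $k$ has a link in exactly one of $y(\emptyset)$ and $y(\{i\})$. So the events $\mathcal T_{kj}$ are disjoint: for different $k$ by Step 1, and for the same $k$ by definition.

Let $I$ count the consumers other than $i$ who have no candidate. Summing over $k$ and $j$ gives $\E[I\sum_j\zeta_{ij}]\le Cn$. But $I$ is a sum of independent indicators with means at least $c$, so $\Pr(I<cn)\le C/n$ for a suitable $c$. As $\sum_j\zeta_{ij}\le n$, the claim follows.

\emph{Step 3: the switch.} Condition on the dyads outside $F$, and in this step compute $\tau$ and $y(\cdot)$ with $F$ deleted. Write $\tau_*=\tau_{ijkl}$. Under $\nu$, the network $\bY$ contains both $ij$ and $kl$ exactly when
\[
U_{ij}+U_{kl}>\tau_*,\qquad U_{ij}>\tau_*-\tau_{kl},\qquad U_{kl}>\tau_*-\tau_{ij}.
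\]
The rest of the network is then $y(\{i,j,k,l\})$, which does not depend on the pairing. Integrating $e^{-u-u'}$ over this region gives
\[
e^{-\tau_*}\psi(\tau_{ij}+\tau_{kl}-\tau_*),\qquad\psi(x)=\begin{cases}e^x,&x\le0,\\1+x,&x>0.\end{cases}
\]
The same holds under $\nu'$ with $\tau_{il}+\tau_{kj}$ in place of $\tau_{ij}+\tau_{kl}$. Since $\psi$ is 1-Lipschitz,
\[
\Delta_{ikjl}\le\E\left[e^{-\tau_*}\left|\tau_{ij}+\tau_{kl}-\tau_{il}-\tau_{kj}\right|\right].
\]
Add and subtract $\tau_i+\tau_j+\tau_k+\tau_l$. By monotonicity of $\tau$ and \eqref{eq:zeta}, the integrand is at most $\zeta_{ij}+\zeta_{kl}+\zeta_{il}+\zeta_{kj}$, computed with $F$ deleted. Restoring $F$ changes the expectation of this sum by at most $C/n$, because $\zeta\le1$ and $F$ contains a candidate with probability at most $C/n$. Summing over tetrads and using Step 2 proves \eqref{eq:goal}.

\subsection*{Model 3}

Let $g$ be the largest network outside $F$ which is self-supporting when the degrees of $i,j,k,l$ are each raised by one. It depends only on dyads outside $F$. Put $\tau_v=\gamma_v(d_v(g)+1)$.

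Suppose that, under $\nu$, $\bY$ contains $ij$ and $kl$. Then $\bY-ij-kl\subseteq g$. Since marginal costs fall, $U_{ij}\ge\tau_i+\tau_j$ and $U_{kl}\ge\tau_k+\tau_l$. Conversely, these two inequalities make $g+ij+kl$ self-supporting. It is then contained in $\bY$ and, by the inclusion just noted, equal to it.

Given the dyads outside $F$, the two inequalities have probability $\exp(-\tau_i-\tau_j-\tau_k-\tau_l)$. The same $g$ and the same probability arise under $\nu'$. So $\Delta_{ikjl}=0$.

\subsection*{Model 2: the consumer-optimal network}

Let $\bar y$ be the outcome of deferred acceptance, with consumers proposing to their candidates in order of preference. I use the following standard facts \citep{GaleShapley62,BB00,Alkan02}. The network $\bar y$ is stable. If $y$ is any stable network, then no link of $y$ is rejected during the algorithm, $y$ has the same degrees as $\bar y$, and $t_i(y)\le t_i(\bar y)$ and $t_j(y)\ge t_j(\bar y)$ for all consumers $i$ and products $j$. As neither network is blocked, it follows that
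\begin{equation}
\begin{aligned}
ij\in\bar y\setminus y&\ \Rightarrow\ U^c_{ij}>t_i(y)\text{ and }U^p_{ij}<t_j(y),\\
ij\in y\setminus\bar y&\ \Rightarrow\ U^c_{ij}<t_i(\bar y).
\end{aligned}\label{eq:polar}
\end{equation}

Attach pointers to a stable network $y$ as follows. A consumer whose quota is full points to her worst partner. Product $j$ points to its favorite among the consumers $i$, if there are any, for whom $ij\notin y$ is a candidate and $U^c_{ij}>t_i(y)$. Cycles of pointers are the rotations of \citet{IL86}.

\emph{Step 1: a stable $y$ equals $\bar y$ if and only if its pointers contain no cycle.} Given a cycle, add the links along product pointers and delete those along consumer pointers. The threshold of each consumer on the cycle rises, so deleted links do not block. The threshold of each product on the cycle becomes the value of its new link. This was the best among consumers willing to link to it, so nothing else blocks. The new network is stable and has higher consumer thresholds. Hence $y\ne\bar y$.

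Conversely let $y\ne\bar y$, and call an agent \emph{moved} if its partners differ in the two networks. A moved product $j$ has a link $kj\in\bar y\setminus y$. By \eqref{eq:polar} it points to some $i$ with $U^p_{ij}\ge U^p_{kj}$. This $i$ is moved, for otherwise $ij$ would block $\bar y$. A moved consumer $i$ has a link in $y\setminus\bar y$, worth less than $t_i(\bar y)$ to her. So her quota is full and her worst link in $y$ is not in $\bar y$. She therefore points to a moved product. Pointers never leave the finite set of moved agents, so they contain a cycle.

\emph{Step 2: pointer paths are short.} Let $\ell_j$ be the number of consumers on the pointer path of $\bY=\bar y$ which starts at $j$. Condition on a network $y$ being stable, and on the values of its links. This fixes the consumer pointers. The other dyads remain independent, each conditioned not to block. So the product pointers are independent, and each is absent with probability at least $(1-C/n)^n\ge c$.

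By Step 1, conditioning further on $\bY=y$ means conditioning on there being no cycle. Removing a pointer cannot create a cycle. So each product pointer is still absent with probability at least $c$, given all the others. It follows that $\E[\ell_j\mid\bY]\le C$.

\emph{Step 3: the switch.} Couple $\nu$ and $\nu'$ by using the same dyads outside $F$, and letting each of $i,j,k,l$ place the same value on its candidate in $F$ under both. Then $g+ij+kl$ is stable under $\nu$ exactly when $g+il+kj$ is stable under $\nu'$. Their pointers agree, except that $i\to j$ (if present) becomes $i\to l$, and $k\to l$ (if present) becomes $k\to j$.

Suppose $\bY=g+ij+kl$ under $\nu$. By Step 1, $\bY=g+il+kj$ under $\nu'$ unless the new pointers contain a cycle. Such a cycle cannot use both changed pointers, as its segment from $l$ to $k$ would have formed a cycle with $k\to l$. So one of two things happened in the original network: $i$ points to $j$ and lies on the path from $l$, or $k$ points to $l$ and lies on the path from $j$.

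Let $\mathcal B_{ikjl}$ be the event that $ij,kl\in\bY$ and one of these occurs. The argument is symmetric in $\nu$ and $\nu'$, so
\[
\Delta_{ikjl}\le\nu(\mathcal B_{ikjl})+\nu'(\mathcal B_{iklj})\le Cn^2\left\{\Pr(\mathcal B_{ikjl})+\Pr(\mathcal B_{iklj})\right\}.
\]
The number of tetrads for which $\mathcal B_{ikjl}$ occurs is at most $2\sum_jD_j\ell_j$. By Step 2 its expectation is at most $Cn$. This proves \eqref{eq:goal}.

\subsection*{Model 2: other stable networks}

All stable networks have the same degrees. So it remains to show that $\E\max_y|\bar y\setminus y|\le C$, the maximum being over stable $y$. The argument is that of \citet{IM05}.

Fix a product $j$ with $D_j\ge1$. When deferred acceptance has ended, make $j$ reject its worst link. The rejected consumer proposes to her next candidate. If that product is full it rejects its worst proposal, and the chain continues. Stop when a proposal reaches $j$, or reaches another product with a vacancy, or when the rejected consumer has no candidate left.

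Suppose that $j$ has different partners in some stable $y$. I claim that the chain stops at $j$. By \eqref{eq:polar} the link which $j$ was made to reject is not in $y$. As long as no link of $y$ has been rejected, every proposal $kl\notin y$ has $U^c_{kl}>t_k(y)$, and so $U^p_{kl}<t_l(y)$ by stability. A product over its quota therefore rejects a link outside $y$, and no link of $y$ is ever rejected. A consumer $k$ who ran out of candidates would have fewer than $d_k(y)$ unrejected ones, which is impossible. A product $l\ne j$ with a vacancy has $t_l(y)=0$, so all its proposals lie in $y$; accepting another would give it more than $d_l(y)$ of them. This proves the claim.

Given the history of proposals, the dyads not yet proposed are independent. Each is conditioned only on not being a candidate which the consumer would already have proposed to. At every step, then, the next proposal goes to $j$ with probability at most $C/n$, while the consumer has no candidate left with probability at least $c$. Given $\bar y$, the chain thus stops at $j$ with probability at most $C/n$. Hence $\E\max_y|\bar y\setminus y|\le(C/n)\sum_j\E D_j\le C$. \qed

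\section{Proof of Theorem \ref{thm:clt}}\label{app:thm2}

Write $H=H_n(\beta_0)$, a function of $\bD$ alone. Under Assumption \ref{ass:index}, Lemma \ref{lem:mgf} applies with $t=\beta-\beta_0$. Tetrad differences of $Z$ equal those of its residual $\tilde Z$. So, for any vector $u$,
\[
u'Q_nu\le16n^2\sum_{i,j:\,D_iD_j\ge1}(\tilde Z_{ij}'u)^2\le Cn^2|\bY|\,u'Hu,
\]
by Lemma \ref{lem:mgf}(i). Also $H\preceq C|\bY|I$. By Lemma \ref{lem:solitary}, with probability approaching one,
\begin{equation}
cnI\preceq H\preceq CnI\quad\text{and}\quad|\bY|\le Cn.\label{eq:good}
\end{equation}

Let $S^*=\sum_{i,j}(Y^*_{ij}-\lambda_{ij}(\beta_0))Z_{ij}$. For fixed $s$, apply Lemma \ref{lem:mgf}(iii) with $t=H^{-1/2}s$. Uniformly over degree vectors satisfying \eqref{eq:good},
\[
\ln\E\left[\exp(s'H^{-1/2}S^*)\mid\bD\right]=\tfrac12\|s\|^2+O(n^{-1/2}).
\]
Hence $H^{-1/2}S^*\overset{D}{\rightarrow}\mathcal N(0,I)$. Theorem \ref{thm:coupling} gives $\E\|S_n(\beta_0)-S^*\|\le C$, so $\xi_n=H^{-1/2}S_n(\beta_0)$ has the same limit.

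By Lemma \ref{lem:mgf}(i) and \eqref{eq:good}, uniformly for $s$ in any bounded set,
\[
L_n(\beta_0+H^{-1/2}s)-L_n(\beta_0)=s'\xi_n-\tfrac12\|s\|^2+o_p(1).
\]
The null space of $H_n(\beta)$ does not depend on $\beta$, so $L_n$ is strictly concave when \eqref{eq:good} holds. It follows that a unique maximizer exists with probability approaching one, and that $H^{1/2}(\hat\beta-\beta_0)=\xi_n+o_p(1)$. Finally, Lemma \ref{lem:mgf}(i) gives $\{H_n(\hat\beta)-H\}/n\overset{p}{\rightarrow}0$. Together with \eqref{eq:good}, this allows $H$ to be replaced by $H_n(\hat\beta)$. \qed

\end{document}
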